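# Continuous-Trace Group C\*-Algebras and the Hausdorff Dual Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a second countable, locally compact group. We prove that if the unitary dual of $G$ is Hausdorff, then $G$ is amenable. For compactly generated $G$, the dual is Hausdorff if and only if $C^*(G)$ has continuous trace, if and only if $G$ is of type I and has relatively compact commutator subgroup. It follows that every groupoid whose $C^*$-algebra has continuous trace is amenable.

## 1. Introduction

All groups and groupoids below are second countable, locally compact and Hausdorff. If $G$ is a group, $C^*(G)$ denotes its full $C^*$-algebra and $\hat G$ its unitary dual, that is, the spectrum of $C^*(G)$. We write $\lambda_G$ for the left regular representation, $1_G$ for the trivial representation, and $\prec$ for weak containment. A subset of $G$ is *bounded* if its closure is compact. Recall that $C^*(G)$ has continuous trace precisely when $\hat G$ is Hausdorff and each point of $\hat G$ satisfies *Fell's condition*: near that point, some positive element of $C^*(G)$ is represented by rank one projections [9, §4.5].

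Fulman, Muhly and Williams [11] asked when a groupoid crossed product has continuous trace. They found the answer when the coefficient algebra has continuous trace and the action on its spectrum is free: the action must be proper. At the other extreme, the groupoid consists entirely of isotropy. The basic case there is the following.

**Question.** *For which groups $G$ does $C^*(G)$ have continuous trace? For which is $\hat G$ Hausdorff?*

The dynamical theory does not address this case. The criterion of Muhly, Renault and Williams [23] assumes that the isotropy is abelian. For continuously varying non-abelian stabilizers, the criterion of Williams [27] includes the condition that an algebra built from the stabilizers have continuous trace. See also Echterhoff [10].

The second half of the Question is known as the Hausdorff dual problem. Baggett [2] proved in 1972 that a group with discrete dual is compact. Liukkonen [18] then showed that a type I group with a compact, conjugation invariant neighborhood of the identity has Hausdorff dual if and only if its conjugacy classes are bounded. For discrete groups the answer is that the center must have finite index (see [24]).

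Baggett and Sund [3] solved the problem for connected groups in 1981: the dual is Hausdorff if and only if the group is abelian modulo a compact normal subgroup. Bekka and de la Harpe list the known cases in [5, Remark 1.D.17] and note the lack of a general characterization. The main obstacle is the class of totally disconnected groups, where Lie theory is unavailable and there are many non-algebraic groups of type I [14].

We answer the Question for all compactly generated groups, and obtain a structure theorem valid for all groups.

**Theorem 1.** *Let $G$ be a second countable, locally compact group.*

(a) *If $G$ is compactly generated, the following are equivalent:*

 (i) *$C^*(G)$ has continuous trace;*

 (ii) *$\hat G$ is Hausdorff;*

 (iii) *$G$ is of type I and its commutator subgroup is bounded.*

(b) *In general, if $\hat G$ is Hausdorff, then every compactly generated closed subgroup of $G$ has bounded commutator subgroup. In particular, $G$ is amenable and unimodular.*

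Thus a group with property (T) and Hausdorff dual is compact, which contains Baggett's theorem. Here are two further consequences.

**Corollary 2.** *A Lie group $G$, with any number of components, has Hausdorff dual if and only if it is of type I and its conjugacy classes are bounded.*

*Proof.* Under either hypothesis, $G$ is of type I and its compactly generated open subgroups have bounded commutator subgroups, by Theorem 1 or by [13, Theorem 3.20]. So the identity component $G_0$ has a largest compact subgroup $C$, and $G_0/C\cong\mathbb R^n$. For $g\in G$, the group $\langle G_0,g\rangle$ has bounded commutator subgroup. Hence the linear map $\operatorname{Ad}g-1$ of $\mathbb R^n$ has bounded range, and is zero. The preimage of a closed ball is therefore a compact invariant neighborhood of $e$, and Liukkonen's theorem applies. ∎

**Corollary 3.** *Let $\mathcal G$ be a groupoid with Haar system. If $C^*(\mathcal G)$ has Hausdorff spectrum, in particular if it has continuous trace, then $\mathcal G$ is amenable.*

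*Proof.* The algebra is CCR, so the orbits are closed [26]. By [22], the $C^*$-algebra of each isotropy group is then Morita equivalent to a quotient of $C^*(\mathcal G)$. So the isotropy groups have Hausdorff duals, and are amenable. A groupoid with $T_0$ orbit space and amenable isotropy groups is amenable [28, Theorem 9.86]. ∎

We do not obtain a classification of groups that are neither compactly generated nor Lie, and two examples show that it would have to look different. The type I group $\mathbb Q_p\rtimes\mathbb Z_p^\times$ satisfies the conclusion of (b), but its dual is not Hausdorff. The group $\bigl(\bigoplus_{\mathbb N}\mathbb Z/3\bigr)\rtimes\prod_{\mathbb N}\{\pm1\}$ has an unbounded conjugacy class. Its $C^*$-algebra nevertheless has continuous trace by [27], because the stabilizers of the points of $\prod_{\mathbb N}\mathbb Z/3$ vary continuously.

## 2. Sufficiency in Theorem 1

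This direction is a short consequence of known results.

*Proof that* (iii) *implies* (i). Put $N=\overline{[G,G]}$. Liukkonen's theorem shows that $\hat G$ is Hausdorff. Let $F\subset\hat G$ be the set of points satisfying Fell's condition. It is open, it is invariant under multiplication by characters of $G$, and it is dense because $G$ is of type I [9, §4.5].

Let $\pi\in\hat G$. The irreducible summands of $\pi|_N$ form the $G$-orbit of some $\tau\in\hat N$. The set of $\rho\in\hat G$ with $\tau\subset\rho|_N$ is open, so it contains some $\rho\in F$. Since $G/N$ is abelian,
$$\rho\prec\rho\otimes\lambda_{G/N}\cong\operatorname{Ind}_N^G(\rho|_N)\prec\operatorname{Ind}_N^G(\pi|_N)\cong\pi\otimes\lambda_{G/N}.$$
So $\rho$ lies in the closure of $\{\chi\pi:\chi\in\widehat{G/N}\}$. Hence some $\chi\pi$ lies in $F$, and so does $\pi$. ∎

## 3. Necessity in Theorem 1

Suppose that $\hat G$ is Hausdorff. We use the following standard consequences (see [9]).

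- The group $G$ is CCR, hence of type I, and so are its open subgroups.
- The quotient groups of $G$ have Hausdorff duals.
- The functions $\pi\mapsto\|\pi(x)\|$, $x\in C^*(G)$, are continuous on $\hat G$.
- Bounded continuous functions on $\hat G$ are central multipliers of $C^*(G)$ (the Dauns–Hofmann theorem).

It remains to prove part (b). We first treat amenable groups and the identity component. The real work concerns totally disconnected groups, and it is guided by the semisimple case, where inseparable points occur at the ends of complementary series [19]. From the Hausdorff property we extract a flag space, a minimal parabolic subgroup and an open Bruhat cell. These suffice to build a complementary series, and its end gives a contradiction.

### Reduction to totally disconnected groups

The first proof uses a rescaling argument of the kind familiar from the study of reduced cohomology [25].

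**Proposition 4.** *If $G$ is amenable and $\hat G$ is Hausdorff, then every compactly generated open subgroup $H$ of $G$ has bounded commutator subgroup.*

*Proof.* Let $C$ be a compact symmetric neighborhood of $e$ that generates $H$. Fix a continuous probability density $f=f_0^**f_0$ supported in $C$. For $\pi\in\hat G$, let $p_\pi$ be the spectral projection of $\pi(f)$ for $[\frac12,1]$. We claim that for all $\pi$ in some neighborhood $\mathcal W$ of $1_G$,
$$\|\pi(f)-p_\pi\|<\tfrac14,\qquad \sup_{g\in C}\|(\pi(g)-1)p_\pi\|\le\tfrac12,\qquad p_\pi\in\pi(H)'.\tag{1}$$

Let $\pi_n\to1_G$ and write $p_n=p_{\pi_n}$. By continuity of norms, $\|\pi_n(k)\|\to0$ whenever $\int k=0$, uniformly on compact subsets of $L^1(G)$. Taking $k=f*f-f$ gives $\|\pi_n(f)-p_n\|\to0$. Taking $k_g=\delta_g*f-f$, $g\in C$, gives the second assertion of (1) for large $n$.

For the third, put $d_n(\cdot)=(1-p_n)\pi_n(\cdot)p_n$ and $\epsilon_n=\sup_{g\in C}\|d_n(g)\|$. We have
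$$d_n(xy)=d_n(x)\pi_n(y)p_n+(1-p_n)\pi_n(x)d_n(y),\tag{2}$$
so $\|d_n(g)\|\le m\epsilon_n$ on $C^m$. Since $d_n(k_g)=d_n(g)\pi_n(f)$, we also have $\|d_n(g)\|\le2\|d_n(k_g)\|$.

Choose a probability density $u$ supported in $C$ with $\|u*k_g-k_g\|_1\le\frac1{12}$ for all $g\in C$. By (2),
$$\|d_n(k_g)\|\le\tfrac14\epsilon_n+\|d_n(u*k_g)\|\le\epsilon_n\Bigl(\tfrac14+\|\pi_n(k_g)\|+4\|(1-p_n)\pi_n(u)\|\Bigr).$$
As $\|\pi_n(u)-p_n\|\to0$, this yields $\epsilon_n\le(\frac12+o(1))\epsilon_n$. So $\epsilon_n=0$ eventually, and the claim follows.

Take a continuous $z:\hat G\to[0,1]$ supported in $\mathcal W$ with $z(1_G)=1$. Take a continuous function $\psi$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac34,1]$. Then $x=z\psi(f)$ satisfies $\pi(x)=z(\pi)p_\pi$ for all $\pi$. By (1), for every $g$ in $\tilde C=\bigcup_{h\in H}hCh^{-1}$,
$$x^*(g-1)^*(g-1)x\le\tfrac14x^*x.$$
Since $G$ is amenable, $\lambda_G(x)\ne0$. A unit vector $\eta$ in its range satisfies $\|\lambda_G(g)\eta-\eta\|\le\frac12$ on $\tilde C$. Coefficients of $\lambda_G$ vanish at infinity, so $\tilde C$ is bounded.

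Thus all conjugacy classes of $H$ are bounded. A compactly generated group with this property has bounded commutator subgroup [13, Theorem 3.20]. ∎

Every compactly generated subgroup lies in an open one. So part (b) will follow once we know that $G$ is amenable. We shall detect the failure of the Hausdorff property with the next lemma.

**Lemma 5.** *Suppose that $\hat G$ is Hausdorff. Let $G_2\subset G_1$ be open subgroups of finite index in $G$, with $G_2$ normal. Let $\sigma_n\in\hat G_1$ and $\tau_1,\tau_2\in\hat G_2$ satisfy*
$$\|\tau_i(x)\|\le\liminf_n\|\sigma_n(x)\|\qquad(x\in C^*(G_2),\ i=1,2).$$
*Then $\tau_1$ and $\tau_2$ are conjugate under $G$.*

*Proof.* Choose an irreducible summand $\Pi_n$ of $\operatorname{Ind}_{G_1}^G\sigma_n$ whose restriction contains $\sigma_n$. The sets $\{\pi:\|\pi(x)\|\ge\epsilon\}$ are compact, so a subsequence of $(\Pi_n)$ converges to some $\Pi\in\hat G$. Continuity of norms gives $\tau_i\prec\Pi|_{G_2}$. By Clifford theory, $\Pi|_{G_2}$ is a finite sum of mutually conjugate irreducible representations. Points of $\hat G_2$ are closed, so $\tau_1$ and $\tau_2$ are among them. ∎

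**Corollary 6.** *If $\hat G$ is Hausdorff, then the identity component $G_0$ is amenable.*

*Proof.* The quotient $S$ of $G_0$ by its amenable radical is a connected semisimple Lie group with trivial center and no compact factors. The image of $G$ in $\operatorname{Aut}S$ is a quotient of $G$, and it contains $S$ as an open normal subgroup of finite index.

Suppose that $S\ne\{e\}$, and consider the spherical principal series $I(t\rho)$, where $\rho$ is the half sum of the positive roots. By Kostant [17], there is a first $t_0\in(0,1]$ at which it is reducible, and it is irreducible and unitarizable for $0\le t<t_0$. By Miličić [19], every irreducible subquotient of $I(t_0\rho)$ is unitarizable and is a limit of $I(t\rho)$ in $\hat S$ as $t\uparrow t_0$.

Exactly one composition factor has a nonzero vector fixed by a maximal compact subgroup. This property is invariant under $\operatorname{Aut}S$, which contradicts Lemma 5. ∎

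*It now suffices to prove that $G/G_0$ is amenable. Accordingly, all groups in the rest of the paper are totally disconnected.*

For a compact open subgroup $K$, let $e_K$ be its normalized Haar measure. The elements $T_g=e_Kge_K$ span the Hecke algebra $\mathcal H(G,K)$. In an irreducible representation of a CCR group, the $K$-fixed vectors form a finite dimensional module over this algebra, which is simple or zero.

Compact open subgroups have open orbits on homogeneous spaces. We always equip a homogeneous space with a Radon measure $\nu$ of full support that is invariant under some compact open subgroup. The derivative $J(g,\cdot)=d(g\nu)/d\nu$ is then positive and locally constant. The quasi-regular representation on $L^2(\nu)$ is $f\mapsto J(g,\cdot)^{1/2}f(g^{-1}\cdot)$.

### The flag space

A compact $H$-space is *strongly proximal* if the orbit closure of every probability measure contains a point mass. A probability measure on such a space that is fixed by a cocompact subgroup has compact orbit, so it is a point mass. Consequently:

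(∗) *A closed, cocompact, amenable subgroup fixes exactly one point of a strongly proximal space.*

The existence of $P$ in the next result is an instance of the type I conjecture of Caprace, Kalantar and Monod [6]. For Gelfand pairs it is a theorem of Monod [21]. We also need the irreducibility assertion. Step 2 of the proof is a form of asymptotic Schur orthogonality (compare [1, 15]).

**Proposition 7.** *Let $H$ be a compactly generated CCR group. Then $H$ has a closed, cocompact, amenable subgroup $P$ such that $L^2(H/P)$ is irreducible and $H/P$ is strongly proximal.*

*Proof.* Fix a compact open subgroup $K$. Fix a symmetric, bi-$K$-invariant probability measure $\mu$ whose support $\Sigma$ is compact, contains $K$ and generates $H$. Put $r=\|\lambda_H(\mu)\|$.

*Step 1: a positive coefficient.* View the state space $\mathcal S$ of $e_KC^*_r(H)e_K$ as a compact convex set of functions $\varphi(g)=\varphi(T_g)$. Each $\varphi\in\mathcal S$ is a pointwise limit of states $\sum_i\langle\lambda_H(\cdot)\eta_i,\eta_i\rangle$ with $K$-invariant $\eta_i$. Replacing $\eta_i$ by $|\eta_i|$, we find $\psi\in\mathcal S$ with $\psi\ge|\varphi|$. In particular, the maximum of $\varphi(\mu)$ on $\mathcal S$ is $r$.

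Let $g_1,g_2,\dots$ represent the double cosets of $K$. Maximize successively $\varphi(\mu)$, $\operatorname{Re}\varphi(g_1)$, $\operatorname{Re}\varphi(g_2)$, and so on. This leaves a nonempty closed face whose members all have the same real part. If $\varphi$ lies in this face, then so does $\psi$, and hence $\varphi=\psi\ge0$. So the face consists of one pure state.

We obtain an irreducible $\pi\prec\lambda_H$ and a $K$-fixed unit vector $\xi$ such that $\pi(\mu)\xi=r\xi$ and $\Xi(g):=\langle\xi,\pi(g)\xi\rangle\ge0$. Thus
$$\int\Xi(h^{-1}g)\,d\mu(h)=r\,\Xi(g).\tag{3}$$
This gives $\mu(hK)\,\Xi(h^{-1}g)\le r\,\Xi(g)$. Hence $\Xi>0$, and $\Xi(hg)/\Xi(g)$ is bounded in $g$ for each $h\in H$.

Let $V$ be the linear span of $\pi(H)\xi$. For each $v\in V$, the coefficient $\langle v,\pi(g)\xi\rangle$ is bounded by a multiple of $\Xi(g)$. Since $H$ is CCR, $V^{K'}$ is the whole finite dimensional space of $K'$-fixed vectors of $\pi$, for every compact open $K'$.

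*Step 2: an orthogonality relation.* Choose nonnegative, compactly supported, left $K$-invariant unit vectors $\eta_n\in L^2(H)$ with $\langle\lambda_H(\mu)\eta_n,\eta_n\rangle\to r$. Put $u_n=\eta_n/\Xi$. By (3) and the symmetry of $\mu$,
$$r-\langle\lambda_H(\mu)\eta_n,\eta_n\rangle=\tfrac12\iint\bigl(u_n(h^{-1}g)-u_n(g)\bigr)^2\,\Xi(h^{-1}g)\,\Xi(g)\,dg\,d\mu(h).$$
The inner integral depends only on $hK$, so it tends to $0$ for each $h\in\Sigma$. Since $\int u_n^2\,\Xi^2=1$, the Cauchy–Schwarz inequality gives
$$\int|u_n(hg)^2-u_n(g)^2|\,\Xi(g)^2\,dg\to0\qquad(h\in\Sigma).\tag{4}$$

Consider the Hermitian forms
$$q_n(v,w)=\int\langle v,\pi(g)\xi\rangle\,\langle\pi(g)\xi,w\rangle\,u_n(g)^2\,dg$$
on $V$. They are pointwise bounded, and $V$ has countable dimension, so we may assume that they converge pointwise. The limit is $H$-invariant by (4), and it takes the value $1$ at $(\xi,\xi)$. Schur's lemma on each $V^{K'}$ shows that
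$$q_n(v,w)\to\langle v,w\rangle.\tag{5}$$

*Step 3: the space $H/P$.* Let $\mathcal C(K')\subset V^{K'}$ be the closed convex cone generated by the vectors $\pi(e_{K'}g)\xi$. Any two vectors in these cones have nonnegative inner product.

The projections onto unit vectors of $\mathcal C(K')$ form a compact set of operators of trace one, so they generate a closed convex cone. By (5), that cone contains the identity of $V^{K'}$. Thus $1=\sum_{i=1}^m\langle\,\cdot\,,v_i\rangle v_i$ with nonzero $v_i\in\mathcal C(K')$.

The Gram matrix of the $v_i$ is an orthogonal projection with nonnegative entries. By the Perron–Frobenius theorem its irreducible blocks have rank one. So any two $v_i$ are proportional or orthogonal, and $\mathcal C(K')$ contains an orthonormal basis $\mathcal E(K')$ of $V^{K'}$. This basis generates the cone, since inner products in the cone are nonnegative. It is therefore unique, and $\pi(h)\mathcal E(K')=\mathcal E(hK'h^{-1})$.

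Let $K''\subset K'$. The members of $\mathcal E(K')$ are nonnegative combinations of members of $\mathcal E(K'')$, with disjoint supports. Every $b\in\mathcal E(K'')$ occurs in one of them, because $\langle\pi(e_{K'})b,b\rangle>0$. This defines compatible surjections $\mathcal E(K'')\to\mathcal E(K')$. When $K''$ is normal in $K'$, the fibers are the $K'$-orbits, because $\mathcal C(K')$ is the set of $K'$-fixed vectors in $\mathcal C(K'')$.

Hence $X=\varprojlim\mathcal E(K')$ is a compact $H$-space, and its $K'$-orbits are the open sets $X_b$ lying over the points $b\in\mathcal E(K')$. Put $\zeta=\sum_{b\in\mathcal E(K)}b$. For $K'\subset K$ and $b\in\mathcal E(K')$, set $\nu(X_b)=\langle\zeta,b\rangle^2$. This defines a $K$-invariant measure of full support on $X$.

The rule $b\mapsto\nu(X_b)^{-1/2}1_{X_b}$ is consistent as $K'$ shrinks. It defines a unitary that carries $\pi$ to the quasi-regular representation on $L^2(X,\nu)$. The $H$-orbits are open and $\pi$ is irreducible, so $X=H/P$ for a closed cocompact subgroup $P$.

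*Step 4: $P$ is amenable.* Realize $\lambda_H=\operatorname{Ind}_P^H\lambda_P$ on functions $\theta:H\to L^2(P)$ with $\theta(gp)=\lambda_P(p)^{-1}\theta(g)$. Let $\theta_n$ correspond to $\eta_n$, and put $\zeta_n(gP)=\|\theta_n(g)\|$. Then
$$\langle\lambda_H(\mu)\theta_n,\theta_n\rangle\le\langle\pi(\mu)\zeta_n,\zeta_n\rangle\le r,\tag{6}$$
and the left side tends to $r$. We may assume that $\zeta_n$ converges in the finite dimensional space $L^2(X)^K$. The limit is a nonnegative eigenvector of $\pi(\mu)$, so it is strictly positive.

Put $\theta_n'=\theta_n/\zeta_n$. The difference between the first two terms of (6) is
$$\tfrac12\iint J(h,gP)^{1/2}\,\zeta_n(h^{-1}gP)\,\zeta_n(gP)\,\|\theta_n'(h^{-1}g)-\theta_n'(g)\|^2\,d\nu(gP)\,d\mu(h).$$
The last factor depends only on $hK$ and on the $(K\cap hKh^{-1})$-orbit of $gP$. It therefore tends to $0$ uniformly for $g\in H$ and $h\in\Sigma$, and hence uniformly for $h$ in any compact set. Taking $g=e$ and $h\in P$, we see that the unit vectors $\theta'_n(e)$ are almost invariant for $\lambda_P$. So $P$ is amenable.

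*Step 5: strong proximality.* The Furstenberg boundary $\partial H$ is a minimal, strongly proximal space with an equivariant map to $\operatorname{Prob}(X)$ [12]. By (∗), $\partial H=H/P_1$ with $P_1\supset P$. The image of the base point in $\operatorname{Prob}(X)$ is $P_1$-invariant. Its projection to $\partial H$ must be the point mass at the unique fixed point of $P$.

So $P_1/P$ has an invariant probability measure, and $L^2(P_1/P)$ contains $1_{P_1}$. This representation induces to the irreducible representation $L^2(H/P)$, so $P_1=P$. ∎

### Parabolic subgroups

We recall what we need from Willis's theory. For an element $a$ of a group, put
$$A_a=\{g:\{a^{-n}ga^n\}_{n\ge0}\text{ is bounded}\},\qquad U_a=\{g:a^nga^{-n}\to e\},$$
and put $L_a=A_a\cap A_{a^{-1}}$ and $N_a=\overline{U_{a^{-1}}}$. For a compact open subgroup $K$, put
$$K_\pm=\bigcap_{n\ge0}a^{\pm n}Ka^{\mp n},\qquad K_0=K_+\cap K_-,\qquad K_{\pm\pm}=\bigcup_{n\ge0}a^{\pm n}K_\pm a^{\mp n}.$$
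The group $K$ is *tidy above* for $a$ if $K=K_+K_-$. It is *tidy* if, in addition, $K_{++}$ and $K_{--}$ are closed. The following facts come from [29], [4], [20] and [7].

**(W1)** Every compact open subgroup contains one that is tidy above. Tidy subgroups exist and are stable under finite intersections. The intersection of all of them is $N_a\cap L_a$, which is thus compact.

**(W2)** The group $A_a$ is closed, it normalizes $U_{a^{-1}}$, and $A_a=U_{a^{-1}}L_a$. If $K$ is tidy, then $A_a\cap K=K_+\subset U_{a^{-1}}K_0$ and $N_a\subset K_{++}$. In particular, $N_a$ is amenable.

**(W3)** The scale $s(a)=\lim_n[a^nKa^{-n}:K\cap a^nKa^{-n}]^{1/n}$ does not depend on the compact open subgroup $K$. We have $s(a)=s(a^{-1})=1$ if and only if $a$ normalizes a compact open subgroup.

**(W4)** If $K$ is tidy above, then $(KaK)^n=Ka^nK$ for $n\ge1$. Moreover, for each $k\in K$ there is $t\in K$ with $(ka)^n\in ta^nK$ for all $n\ge0$.

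Write $x\sim y$ if $\{x^{-n}y^n\}_{n\ge0}$ is bounded. This is an equivalence relation preserved by conjugation. If $x\sim y$, then $A_x=A_y$ and $s(x^{\pm1})=s(y^{\pm1})$. For $j\ge1$ we have $A_{a^j}=A_a$, and $ga^jg^{-1}\sim a^j$ if and only if $g\in A_a$.

Suppose that $a$ normalizes no compact open subgroup, and let $K$ be tidy. By (W3), no nonzero power of $a$ lies in $K_{++}$. So the open subgroup $S_a=K_{++}\langle a\rangle$ of $A_a$ has a continuous homomorphism $j:S_a\to\mathbb Z$ with kernel $K_{++}$ and $j(a)=1$. Moreover,
$$q\sim a^{j(q)}\qquad\text{whenever }q\in S_a\text{ and }j(q)\ge1.\tag{7}$$
Indeed, if $q=a^ju$ with $u\in a^mK_+a^{-m}$, then $a^{-jn}q^n\in a^mK_+a^{-m}$ for all $n\ge0$.

The next proposition is where the Hausdorff property supplies geometry. The eigenvector in its proof is borrowed from the theory of Jacquet modules [8].

**Proposition 8.** *If $\hat G$ is Hausdorff and $a\in G$ normalizes no compact open subgroup, then $G/A_a$ is compact.*

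*Proof.* Let $K$ be tidy for $a$, put $S=S_a$, and use a $K$-invariant measure on $G/S$. For $\omega\in\mathbb T$, let $\rho_\omega$ be the representation induced from the character $\omega^j$ of $S$. It acts on functions satisfying $f(gq)=\omega^{-j(q)}f(g)$. Since $j$ vanishes on compact subgroups, for each $g\in G$ there is a unique $K$-fixed unit vector $f_g$ that is supported on $KgS$ and positive at $g$.

We first prove the following assertion.

(†) *For each $\pi\in\hat G$, there are only finitely many $\omega$ with $\pi\prec\rho_\omega$.*

Since $KS=K_-S$, we have $\rho_\omega(a^n)f_e=\omega^nw_nf_e$ for $n\ge1$. Here $w_n$ is a nonzero, nonnegative function on $G/S$ that is independent of $\omega$ and supported on $a^nK_-a^{-n}S/S$. Averaging over $K$ gives
$$\rho_\omega(T_a)f_e=\omega\vartheta f_e,$$
with $\vartheta>0$ independent of $\omega$.

The supports of the $w_n$ shrink to the base point. So, for any open subgroup $K'\subset K$ and large $n$, the vector $\rho_\omega(e_{K'}a^n)f_e$ is a nonzero multiple of $1_{K'S}f_e$. Hence $f_e$ is cyclic.

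Let $\pi\prec\rho_\omega$, and suppose that $\omega\vartheta$ is not an eigenvalue of $\pi(T_a)$. Put $y=(T_a-\omega\vartheta e_K)^*(T_a-\omega\vartheta e_K)$. Then $\|\pi(e_K-\epsilon y)\|<1-\delta$ for some $\epsilon,\delta>0$, and this inequality persists near $\pi$. So there is a central multiplier $z\ge0$ with $z(\pi)=1$ and $\delta ze_K\le\epsilon zy$.

As $\rho_\omega(y)f_e=0$, we get $\rho_\omega(z)f_e=0$, and so $\rho_\omega(z)=0$ by cyclicity. This contradicts $\pi\prec\rho_\omega$. Thus $\omega\vartheta$ is an eigenvalue of the finite rank operator $\pi(T_a)$, which proves (†).

Now suppose that $g_nA_a\to\infty$ in $G/A_a$. We claim that for each compact set $C$,
$$S\cap g_n^{-1}Cg_n\subset\ker j\quad\text{for all large }n.\tag{8}$$
Grant this for the moment. The number $\langle\rho_\omega(h)f_{g_n},f_{g_n}\rangle$ depends on $\omega$ only through the values of $\omega^j$ on $S\cap g_n^{-1}Kh^{-1}Kg_n$. For each $h$ it is therefore eventually independent of $\omega$. Along a subsequence, these bi-$K$-invariant positive definite functions converge to a function $\varphi$ with $\varphi(e)=1$ that is independent of $\omega$. Any irreducible representation weakly contained in the GNS representation of $\varphi$ is weakly contained in every $\rho_\omega$. This contradicts (†).

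It remains to verify (8). If it fails, then after passing to a subsequence there are $q_n\in S$ with $j_n=j(q_n)\ge1$ and $g_nq_ng_n^{-1}\to c$. Let $W$ be tidy above for $c$. By (7) and (W4), for large $n$ there are $t_n\in W$ with
$$g_na^{j_n}g_n^{-1}\sim t_nct_n^{-1}.$$
Hence $s(a^{\pm1})^{j_n}=s(c^{\pm1})$, and $j_n$ is constant by (W3). It follows that $g_m^{-1}t_mt_n^{-1}g_n\in A_a$ for all large $m$ and $n$. So $g_n\in Wg_mA_a$, which is impossible for fixed $m$ and $n\to\infty$. ∎

The conclusion passes to any open subgroup $H\ni a$, since the $H$-orbits in $G/A_a$ are open and closed. In such an $H$, *every subgroup $A_c$ is open or cocompact.*

### A minimal parabolic subgroup

For closed subgroups $B$ and $B'$, write $B\preceq B'$ if $B\cap B'$ has finite index in $B$. This relation is transitive. The base point of a coset space will always be called $o$. We say that $c\in B$ *contracts* $\Gamma/B$ if $o$ has a neighborhood $O$ with $c^nO\to o$, meaning that $c^nO$ is eventually inside any given neighborhood of $o$.

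**Lemma 9.** *Let $B$ be a closed subgroup of a group $\Gamma$, and let $c\in B$.*

1. *The element $c$ contracts $\Gamma/B$ if and only if $B\cap A_c$ is open in $A_c$. In that case it contracts $E/(E\cap B)$ for every closed subgroup $E\ni c$.*
2. *If $c$ contracts $\Gamma/B$ and $\Gamma/B$ has an invariant probability measure, then $\Gamma/B$ is finite.*
3. *If $c$ contracts $\Gamma/B$ and $\Gamma/B$ is compact, then $A_c\preceq B$.*
4. *In the situation of part 3, every closed, cocompact, amenable subgroup $P$ satisfies $P\preceq gBg^{-1}$ for some $g\in\Gamma$.*
5. *If $a\in\Gamma$ and $b\in L_a$, then $a^nb$ contracts $\Gamma/A_a$ for all large $n$.*

*Proof.* *Part 1.* Suppose that $B\cap A_c$ is open in $A_c$. Choose $K$ tidy above for $c$ with $K\cap A_c\subset B$. Then the sets $c^nKo=c^nK_-c^{-n}o$ decrease to $K_0o=\{o\}$.

Conversely, let $c^nO\to o$ with $O$ open. If $u\in U_{c^{-1}}$, then $uo\in c^nO$ for all large $n$. So $N_c\subset B$. By (W1), there is a tidy $K$ with $Ko\subset O$. Then $K_+o\subset c^nO$ for all $n$, so $K_+\subset B$. The last assertion follows from the criterion just proved.

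*Part 2.* All the sets $c^nO$ have the same positive measure, so $o$ is an atom.

*Part 3.* By part 1, compact subsets of $A_c$ have finite images in $\Gamma/B$. For $q\in A_c$, the points $c^{-n}qo=(c^{-n}qc^n)o$, $n\geq 0$, therefore form a finite set. So every point of $A_co$ is periodic under $c$.

Let $K$ be tidy, and suppose that $y,y'\in A_co$ lie in the same $K$-orbit. By (W2), $y'=uky$ with $u\in U_c$ and $k\in K_+$. If $c^m$ fixes $y'$ and $ky$, then
$$y'=(c^{mn}uc^{-mn})ky\to ky.$$
So $y'$ lies in the finite set $K_+y$. There are finitely many $K$-orbits, so $A_co$ is finite.

*Part 4.* Let $m$ be a $P$-invariant probability measure on $\Gamma/B$. Its $\Gamma$-orbit is compact. Choose $g$ with $(gm)(O)>0$. A limit point of $c^ngm$ has an atom and is a translate of $m$. The atoms of $m$ of largest mass then form a finite $P$-invariant set.

*Part 5.* The closure $D$ of $\{a^iba^{-i}:i\in\mathbb Z\}$ is compact, fixes $o$, and satisfies $aD=Da$. By part 1 there is a neighborhood $O$ with $a^nO\to o$. Then $a^{n-1}DO\subset O$ for large $n$, and hence $(a^nb)^kO\subset a^k(a^{n-1}D)^kO\subset a^kO$. ∎

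**Proposition 10.** *Let $H$ be a compactly generated group in which every $A_c$ is open or cocompact. Let $P$ be a closed, cocompact, amenable subgroup. Then there is $a\in P$ such that $P\preceq A_a$, the group $A_a$ is amenable, and $L_a$ is unimodular.*

*Proof.* Let $\mathcal B$ be the set of closed cocompact subgroups $B$ such that some element of $B$ contracts $H/B$. It is invariant under conjugation. By Lemma 9(1), if $B\in\mathcal B$ and $B\preceq B'$, then $B'\in\mathcal B$. Let $\mathcal B_P=\{B\in\mathcal B:P\preceq B\}$.

*Step 1. For each $B\in\mathcal B_P$ there is $a\in P$ with $P\preceq A_a\preceq B$.*

If $B$ is open, take $a=e$. Otherwise, let $c$ contract $H/B$. By Lemma 9(1), $A_c$ is not open, so it is cocompact. By Lemma 9(3), $A_c\preceq B$. Apply Lemma 9(4) to $B/(B\cap A_c)$ and $P\cap B$. After conjugating $c$ within $B$, we have $P\preceq A_c$.

Since $S_c$ is open in $A_c$, the group $P\cap S_c$ is cocompact in $S_c$. It therefore contains an element $a$ with $j(a)\ge1$. By (7), $A_a=A_c$.

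*Step 2. The set $\mathcal B_P$ is stable under finite intersections.*

By Step 1, it suffices to treat $A'=A_a\cap A_b$, where $a,b\in P$ and $P\preceq A'$. Passing to powers, we may assume that $a,b\in A'$. Put $A=A_a$, $N=N_a$ and $M=A/N$, and denote images in $M$ by bars.

The group $E=\overline{N(P\cap A')}$ is amenable, and $b$ contracts the compact space $E/(E\cap A_b)$. By Lemma 9(2), $E\cap A_b$ is open in $E$. It contains $a$, so it contains $U_{a^{-1}}$. Thus $N\subset A'$, and $M$ acts on $Y=A/A'$.

Keeping $A'$ fixed, replace $b$ by an element of $L_a\cap Nb$. This element still lies in $A'$ and contracts $Y$. Choose a compact open subgroup $W\subset M$, tidy above for $\bar b$, with $b^kWo\to o$. By (W1), there is $K$ tidy for $a$ such that $K_+$ maps into $W$. The set $O=K_+o=K_0o$ is open in $Y$ and invariant under $a$.

The coset $bK_0$ has a finite orbit under conjugation by $a$, because $K_0$ is open in $L_a$. Let $n$ be a large multiple of its period, and put $c=a^nb$. Then
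$$c^k=(a^nba^{-n})(a^{2n}ba^{-2n})\cdots(a^{kn}ba^{-kn})\,a^{kn},$$
so $\bar c^{\,k}\in W\bar b^kW\bar a^{kn}$ by (W4). Hence $c^kO\subset w_kb^kWo$ for some $w_k\in W$. These sets contain $o$, and their diameters tend to $0$ for a $W$-invariant metric on $Wo$. So $c$ contracts $A/A'$.

By Lemma 9(5), $c$ also contracts $H/A$. Thus $A'\cap A_c$ is open in $A\cap A_c$, which is open in $A_c$. So $A'\in\mathcal B_P$.

*Step 3. Let $a\in P$ with $P\preceq A=A_a$, and put $M=A/N_a$. If some closed subgroup $F\ni\bar a$ of $M$ is not unimodular, then $A$ has a subgroup $B\in\mathcal B_P$ of infinite index.*

By (W2), $\bar a$ normalizes a compact open subgroup of $M$. So conjugation by $\bar a$ preserves Haar measure on $F$. Choose $b\in L_a$ with $\bar b\in F$ such that $x\mapsto\bar b^{-1}x\bar b$ strictly increases that measure. Choose $n$ so that $c=a^nb$ contracts $H/A$. Then $x\mapsto\bar c^{-1}x\bar c$ also strictly increases the measure.

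Let $W$ be tidy for $c$. If $A\cap A_c$ were open in $A$, then $W_+\cap A$ would be a compact open subgroup of $A$ mapped into itself by $x\mapsto c^{-1}xc$. Projecting to $M$ and intersecting with $F$ would give a contradiction. So $A\cap A_c$ has infinite index in $A$, and $A_c$ is not open.

Therefore $A_c$ is cocompact, and $A_c\preceq A$ by Lemma 9(3). Hence $A\cap A_c\in\mathcal B$. By Lemma 9(4), some $A$-conjugate of it lies in $\mathcal B_P$.

*Step 4. Conclusion.* Let $\mathcal Q=\{Q\in\mathcal B:Q\supset P\}$, and note that $H\in\mathcal Q$. Suppose that $Q'\subset Q$ are members of $\mathcal Q$ and that the index is infinite. By Lemma 9(2), $Q/Q'$ has no invariant probability measure. So the modular functions $\Delta_Q$ and $\Delta_{Q'}$ differ on $Q'$, and hence on its cocompact subgroup $P$.

On the other hand, fix a compact open subgroup $K$. For $p\in P$, the number $\Delta_Q(p)$ is a ratio of the indices of $Q\cap K\cap pKp^{-1}$ in $Q\cap K$ and in $Q\cap pKp^{-1}$. These indices are bounded independently of $Q$. Since $P$ is compactly generated, it is generated by $P\cap K$ and finitely many further elements. So only finitely many characters $\Delta_Q|_P$ occur.

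It follows that some $Q\in\mathcal Q$ has no subgroup of infinite index belonging to $\mathcal Q$. By Step 1, choose $a\in P$ with $P\preceq A=A_a\preceq Q$.

Suppose that $A$ had a subgroup $B$ as in Step 3. The intersection $B_0=\bigcap_{p\in P}pBp^{-1}$ has finitely many distinct terms, so $B_0\in\mathcal B_P$ by Step 2. The group $PB_0$ is a finite extension of $B_0$, and $B_0\preceq Q$. So $Q\cap PB_0\in\mathcal Q$. By the choice of $Q$, we get $A\preceq Q\preceq B_0\subset B$, a contradiction.

Thus every closed subgroup of $M=A/N_a$ containing $\bar a$ is unimodular. This applies to $M$ and to the closure $F$ of the image of $P\cap A$. So the compact space $M/F$ has an invariant probability measure. Since $F$ is amenable, $M$ is amenable, and hence so is $A$. Finally, $L_a$ maps onto $M$ with compact kernel, so it is unimodular. ∎

### The open cell

We now return to the ambient group, which need not be compactly generated.

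**Proposition 11.** *Suppose that $\hat G$ is Hausdorff and that $G$ is not amenable. Then an open subgroup $G_1$ of finite index acts transitively on an infinite compact space $X$, with base point $o$, so that:*

1. *the representation $L^2(X,\nu)$ is irreducible;*
2. *some $a\in G_1$ contracts $X$, and $U_ao$ is dense in $X$;*
3. *there are a $\sigma$-finite measure $\mathfrak m$ equivalent to $\nu\times\nu$ and a continuous homomorphism $\kappa:G_1\to\mathbb R_{>0}$ with $g\mathfrak m=\kappa(g)\mathfrak m$ for all $g\in G_1$.*

*Proof.* Choose a non-amenable, compactly generated, open subgroup $H$. Take $P$ as in Proposition 7 and $a$ as in Proposition 10. The space $X=H/P$ is infinite. We first prove the three assertions for $H$, for which the first is already known. Write $A$, $A^-$ and $L$ for the groups $A_a$, $A_{a^{-1}}$ and $L_a$ computed in $H$. The group $U_a$ is the same in $H$ and in $G$.

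Applying (∗) to $A$ and to $A\cap P$ shows that $A\subset P$, and the index is finite. So $a$ contracts $X$. The group $A$ is not open, so $a$ normalizes no compact open subgroup. By Proposition 8, $A^-$ is cocompact. It is amenable by (W2), so it fixes a point $o^-\in X$. By Lemma 9(2), $A^-$ has finite index in the stabilizer $P^-$ of $o^-$. Thus $P\cap P^-$ contains $L$ with finite index, and is unimodular.

The orbit $Z=U_ao=A^-o$ is open, since it contains $Ko$ for tidy $K$. Normalize $\nu$ to have mass one, and choose $g_n$ with $g_n\nu\to\delta_o$. Write $g_n^{-1}=c_nq_n$, with $q_n\in A^-$ and $c_n$ in a fixed compact set. Then
$$\nu\bigl(c_n(X\setminus Z)\bigr)=(g_n\nu)(X\setminus Z)\to0.$$
So $Z$ is conull, and therefore dense.

Since $U_a$ fixes $o^-$, Fubini's theorem shows that the $H$-orbit of $(o,o^-)$ is conull in $X\times X$. Its stabilizer $P\cap P^-$ is unimodular. So right Haar measure on $H$ descends to a measure $\mathfrak m$ on this orbit, which $H$ multiplies by a fixed power of $\Delta_H=\Delta_G|_H$. By uniqueness of the quasi-invariant measure class, $\mathfrak m$ is equivalent to $\nu\times\nu$.

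Next we enlarge $H$. Let $\tilde A$, $\tilde A^-$ and $\tilde L$ be the corresponding subgroups of $G$. The first two are cocompact by Proposition 8. For $p\in P$, the group $p\tilde Ap^{-1}$ contains a closed subgroup of finite index in $A$. That subgroup is open in $\tilde A$ and contains a power of $a$. By Lemma 9(1) and 9(3), $\tilde A\preceq p\tilde Ap^{-1}$.

There are only finitely many such conjugates, so $\tilde A_0=\bigcap_{p\in P}p\tilde Ap^{-1}$ has finite index in $\tilde A$. The closed subgroup $Q=P\tilde A_0$ satisfies $Q\cap H=P$. So $X$ is a compact open subset of $G/Q$.

The group $L'=\tilde L\cap\tilde A_0$ fixes $o$ and normalizes $U_a$. It therefore preserves $X=\overline{U_ao}$. Put $G_1=\langle H,L'\rangle$. This open subgroup acts on $X$. It contains $U_aL'$, which has finite index in the cocompact group $\tilde A^-$. So $G_1$ has finite index in $G$, and the first two assertions hold for it.

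For the third, let $l\in L'$. The open subgroup $H\cap lHl^{-1}$ contains $U_a$. So it is transitive on $X$ and, as before, has a conull orbit in $X\times X$. It multiplies the equivalent measures $\mathfrak m$ and $l\mathfrak m$ by the same character. Hence these measures are proportional. ∎

### The complementary series

We construct a complementary series by the continuity method of Kostant and Knapp–Stein [17, 16]. Analytic continuation of intertwining integrals is replaced by linear algebra, as in Bernstein's continuation principle.

*Completion of the proof of Theorem 1.* Suppose that $\hat G$ is Hausdorff and that $G$ is not amenable. Take $G_1$, $X$, $a$, $\mathfrak m$ and $\kappa$ as in Proposition 11, with $\nu(X)=1$.

Let $G_2$ be the intersection of the conjugates of $G_1$, and let $g_1,\dots,g_r$ represent $G/G_2$. The open normal subgroup $G_2$ contains $U_a$, so it is transitive on $X$. Choose a symmetric probability measure $\mu$ on $G_2$ with locally constant, compactly supported density. Take its support so large that each $\mu_i=g_i\mu g_i^{-1}$ satisfies
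$$(\operatorname{supp}\mu_i)\,x=X\qquad\text{for all }x\in X.\tag{9}$$
Then choose a compact open subgroup $K\subset G_2$ so small that:

- $K$ preserves $\nu$ and has at least two orbits in $X$;
- all the $\mu_i$ are bi-$K$-invariant;
- $a^nKo\to o$.

Below, $K'$ ranges over the open subgroups of $K$.

Let $V$ be the space of locally constant functions on $X$. For $z\in\mathbb C$, define a representation of $G_1$ on $V$ by
$$\pi_z(g)f(x)=J(g,x)^zf(g^{-1}x).$$
The finite dimensional spaces $V^{K'}$ do not depend on $z$. The bilinear form $(f,f')=\int ff'\,d\nu$ pairs $\pi_z$ invariantly with $\pi_{1-z}$.

*Step 1: an interval of irreducibility.* For real $z$, the space $V^K$ generates $\pi_z$. Indeed, given $g$ and $K'$, we have $ga^nKo\subset K'go$ for large $n$. Then $\pi_z(e_{K'}ga^n)1_{Ko}$ is a positive multiple of $1_{K'go}$.

The set of real $z$ for which $V^K$ is a reducible $\mathcal H(G_1,K)$-module is closed. It omits $\frac12$, by Proposition 11(1). It contains $1$, since $\pi_1$ preserves the integral. Let $t_0$ be its least element greater than $\frac12$, and put $I=[\frac12,t_0)$.

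Let $z\in I$, and let $V_1\ne0$ be a $\pi_z$-invariant subspace of $V$. If $V_1^K$ were zero, the annihilator of $V_1$ would contain $V^K$. That annihilator is $\pi_{1-z}$-invariant, so it would be all of $V$, which is absurd. So $V_1^K=V^K$, and $V_1=V$. Thus $\pi_z$ is irreducible for $z\in I$, and every $V^{K'}$ is then a simple $\mathcal H(G_1,K')$-module.

*Step 2: invariant forms.* Write $\mathfrak m=k\cdot(\nu\times\nu)$. Then, almost everywhere,
$$k(g^{-1}x,g^{-1}y)\,J(g,x)\,J(g,y)=\kappa(g)\,k(x,y).$$
For $\operatorname{Re}z=1$, the function $k^{1-z}$ has modulus one, so we may define
$$\beta(f,f')=\iint f(x)f'(y)\,k(x,y)^{1-z}\,d\nu(x)\,d\nu(y).$$
A change of variables shows that, with $T_g=e_{K'}ge_{K'}$,
$$\beta(\pi_z(T_g)f,f')=\kappa(g)^{z-1}\beta(f,\pi_z(T_{g^{-1}})f')\qquad(g\in G_1,\ f,f'\in V^{K'}).\tag{10}$$
Also $\beta(1,1)\ne0$ when $z$ is close to $1$.

Regard (10) as a linear system for an unknown bilinear form on $V^{K'}$. It has finitely many unknowns, and its coefficients are entire functions of $z$. Its maximal minors vanish on a line segment, so they vanish identically. Hence (10) has a nonzero solution for every $z\in\mathbb C$.

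At $z=\frac12$, write a nonzero solution as $(Rf,f')$. Then
$$R\,\pi_{1/2}(T_g)=\kappa(g)^{-1/2}\,\pi_{1/2}(T_g)\,R,$$
and $R$ is invertible by irreducibility. The operator $\pi_{1/2}(T_g)$ preserves strict positivity of functions, so it is not nilpotent. Comparing spectral radii gives $\kappa\equiv1$.

*Step 3: positivity.* For $z\in I$, Schur's lemma shows that the solutions of (10) form a line, spanned by a real nondegenerate form. This line depends continuously on $z$, since its graph is closed in the product of $I$ with a projective space. The transpose of a solution is a solution, so the form is symmetric or antisymmetric.

At $z=\frac12$ the form is $(f,f')$. Since $I$ is connected, it is symmetric and definite for every $z\in I$. Normalize it by $\beta(1,1)=1$. By uniqueness, the forms for different $K'$ agree, and they define a $\pi_z$-invariant inner product $\beta(f,\overline{f'})$ on $V$.

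Completing $V$, we obtain a unitary representation $\sigma_z$ of $G_1$ whose spaces of fixed vectors are the simple modules $V^{K'}$. So $\sigma_z\in\hat G_1$ for all $z\in I$.

*Step 4: the end of the series.* Let $z_n\uparrow t_0$ and $d=\dim V^K$. In orthonormal bases, the $\sigma_{z_n}$ give unital $*$-representations of $\mathcal H(G_2,K)$ on $\mathbb C^d$. After passing to a subsequence, these converge pointwise to a $*$-representation $\phi$.

For each $T$, the matrices $\phi(T)$ and $\pi_{t_0}(T)|_{V^K}$ have the same characteristic polynomial. So the two modules have the same composition factors, by the Brauer–Nesbitt theorem. By the choice of $t_0$, we have $\phi=\phi_1\oplus\dots\oplus\phi_m$ with $m\ge2$ and each $\phi_l$ irreducible.

Let $v$ be a unit vector in the space of $\phi_l$. The function $g\mapsto\langle\phi(e_Kge_K)v,v\rangle$ on $G_2$ is a limit of positive definite coefficients of the $\sigma_{z_n}$. Its GNS representation $\tau_l$ is generated by its $K$-fixed vectors, and these form the module $\phi_l$. So $\tau_l\in\hat G_2$, and $\|\tau_l(x)\|\le\liminf_n\|\sigma_{z_n}(x)\|$ for all $x\in C^*(G_2)$. By Lemma 5, all the $\tau_l$ are conjugate under $G$.

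Consider the self-adjoint $T\in\mathcal H(G_2,K)$ for which $\pi_{t_0}(T)$ has strictly positive entries, in the basis of indicator functions of $K$-orbits. They form a convex set, which contains every $\mu_i$ by (9). For such $T$, Perron's theorem says that the spectral radius is a simple eigenvalue and that all other eigenvalues have smaller modulus. So exactly one index $l$ satisfies $\|\phi_l(T)\|=\|\phi(T)\|$. By convexity and continuity, this index does not depend on $T$, and we may call it $1$. Then
$$\sum_{i=1}^r\|\tau_1(\mu_i)\|>\sum_{i=1}^r\|\tau_2(\mu_i)\|.$$

However, conjugation by an element of $G$ permutes the $\mu_i$ up to inner automorphisms of $G_2$. So these two sums are equal for conjugate representations. This contradiction shows that $G$ is amenable. Together with Corollary 6 and Proposition 4, it proves Theorem 1. ∎
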